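# Ricci flow on three-manifolds with cone singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper extends Hamilton's theorem on positive Ricci curvature to closed three-manifolds with cone singularities along a link. When all cone angles are at most $\pi$, the Ricci flow has a solution which keeps the angles and has bounded curvature for positive time. After rescaling, it deforms any metric of positive Ricci curvature into a spherical cone metric. The bound $\pi$ in this theorem is sharp.

## 1. Introduction

Let $M$ be a closed, connected, oriented three-manifold. Hamilton [H1] proved that the Ricci flow
$$\partial_t g=-2\,\mathrm{Ric}$$
deforms every metric of positive Ricci curvature on $M$, after rescaling, into one of constant curvature. He later proved the same for orbifolds [H3], and Kleiner and Lott [KL] carried the flow with surgery over to that setting.

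We are interested in metrics with cone singularities along a link $\Sigma=\bigcup\Sigma_i\subset M$. Near $\Sigma_i$ such a metric is modelled on
$$g_\alpha=dr^2+r^2d\theta^2+dz^2,\qquad \theta\in\mathbb R/\alpha\mathbb Z,$$
where $\alpha=\alpha_i\in(0,2\pi)$ is the *cone angle*. It is called *spherical* if it has curvature one away from $\Sigma$ and is locally isometric to $dr^2+\sin^2r\,d\theta^2+\cos^2r\,dz^2$ along $\Sigma$. Orbifolds correspond to the angles $2\pi/k$. Cone metrics of constant curvature with arbitrary angles in $(0,\pi]$ are the main tool in the proof of the orbifold theorem [BLP], and there are many spherical ones, for example along two-bridge knots [P].

The natural question is whether Hamilton's theorem holds for general cone angles. To my knowledge it has remained open. Flows which keep a cone angle are well understood on surfaces [Y, MRS, PSSW] and in Kähler geometry [CW], where the equation is scalar. For the full system, Vertman [V] and Kröncke and Vertman [KV] obtained short time existence and stability under spectral conditions on the cross section of the cone. Kröncke, Marxen and Vertman [KMV] bounded the Ricci curvature near certain isolated cone points. Marxen and Vertman [MV] solved the Ricci–DeTurck equation on incomplete manifolds, with curvature bounds which degenerate at the singular set. The flow of Lavoyer [L] smooths the singularity out. None of these gives a convergence theorem under a curvature condition in dimension three.

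The first aim of this paper is to construct, for all angles $\alpha_i\le\pi$, a Ricci flow which keeps the angles, has bounded curvature for $t>0$, and obeys the maximum principle (Theorem 4.1). The main aim is to answer the question. We prove that *if all $\alpha_i\le\pi$, the rescaled flow deforms any cone metric of positive Ricci curvature into a spherical cone metric with the same singular link and the same angles* (Theorem 5.5). We also show that *the existence of such a spherical metric fails if $\pi$ is replaced by any larger number* (Theorem 6.1).

The method comes from Yin's work on surfaces [Y]. One solves the equation outside small neighborhoods of the singular set, with a $C^0$ bound that does not see the boundary. Interior estimates on dyadic annuli give a limit, and finiteness of the Dirichlet energy justifies integration by parts. For our system this only gives curvature $O(r^{-2})$, and the new step is to remove that loss. The DeTurck vector field and the gradient of $z$ satisfy equations of the same form, and we improve their regularity one after the other. The DeTurck field is also used to control the Ricci tensor in [KMV]. The role of the angle $\pi$ is familiar from the rigidity theory of cone manifolds [W].

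Section 2 defines cone metrics and the weighted spaces. Section 3 contains the estimates on the model cone. Local existence is proved in Section 4 and convergence in Section 5. The last section treats angles larger than $\pi$.

## 2. Cone metrics and weighted spaces

Set $N=M\setminus\Sigma$. Fix coordinates $(r,\theta,z)$ near each component of $\Sigma$, with $z$ periodic, and extend $r$ to a positive function on $N$. The functions
$$\zeta=x^1+ix^2=re^{i\theta},\qquad x^3=z$$
are local Euclidean coordinates for $g_\alpha$, and $\partial$ denotes differentiation in them. Let $P$ be the space of parallel symmetric 2-tensors of $g_\alpha$. These are the constant tensors invariant under rotation by $\alpha$. They have no mixed components, and for $\alpha\ne\pi$ they are the tensors $a|d\zeta|^2+b\,dz^2$. Each positive element of $P$ is isometric to $g_\alpha$.

**Definition 2.1.** A smooth metric $g$ on $N$ is a *cone metric* with angles $\alpha_i$ if near $\Sigma$ it is uniformly equivalent to $g_\alpha$ and, for some $\sigma\in(0,1]$,
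$$|\partial^kg|\le C_kr^{\sigma-k}\qquad(k\ge1).$$

Integrating the bound for $k=1$, we see that $g$ has a limit $p_X\in P$ at each $X\in\Sigma$, and
$$|g-p_X|\le C\,d(\cdot,X)^\sigma. \tag{2.1}$$

The definition is invariant under the coordinate changes $(x^1,x^2,z)\mapsto(B(z)(x^1,x^2),f(z))$, where $B$ and $f$ are smooth, $f'>0$, and $B$ is a positive symmetric matrix commuting with rotation by $\alpha$. A *model metric* is a smooth metric on $N$ which equals $g_\alpha$ near $\Sigma$ after such a change. Every cone metric is a uniform limit of model metrics. To see this, approximate $X\mapsto p_X$ by a smooth map, choose $B$ and $f$ accordingly, and interpolate in a thin tube.

Finite energy enters through the following lemma.

**Lemma 2.2.** *Let $L$ be either $\partial_i(A^{ij}\partial_j\,\cdot)$, with $A$ symmetric, bounded and uniformly positive, or the Laplacian of metrics $g(t)$ uniformly equivalent to $g_\alpha$ with $\partial_tg$ bounded. Let $v\ge0$ be bounded, and locally Lipschitz away from $\Sigma$. Suppose that*
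$$\partial_tv-Lv\le f-e$$
*weakly away from $\Sigma$, with $f$ integrable and $e\ge0$. Then $|\nabla v|^2$ and $e$ are locally integrable across $\Sigma$, and the inequality holds weakly across $\Sigma$.*

*Proof.* Take logarithmic cutoffs $\chi_j(r)\to1$ which vanish near $\Sigma$ and satisfy $\int|\nabla\chi_j|^2\to0$. Let $\varphi\ge0$ be a test function. Testing with $\chi_j^2\varphi^2v$ bounds $\iint\chi_j^2\varphi^2|\nabla v|^2$ independently of $j$. Now test with $\chi_j\varphi$. The error is at most $C\iint\varphi|\nabla v||\nabla\chi_j|$, which tends to zero. ∎

The map $\theta\mapsto2\pi\theta/\alpha$ is bi-Lipschitz from the cone to Euclidean space and has constant Jacobian. So the De Giorgi–Nash–Moser theory [LSU, Chapter III] applies to the first kind of operator.

Local estimates will be made on the cylinders
$$Q_\rho=\{0<r<\rho,\ |z|<\rho,\ -\rho^2<t\le0\}.$$
We write $D^I$ for a product of the tangential derivatives $\partial_z$ and $\partial_t$.

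**Definition 2.3.** A smooth function or tensor $u$ on $Q_1$ belongs to $\mathcal A^s$ if
$$|\partial^kD^Iu|\le C_{k,I,\rho}\,r^{s-k}\quad\text{on }Q_\rho$$
for all $k\ge0$, all $I$ and all $\rho<1$. We write $\mathcal S$ for the smooth functions, or $P$-valued functions, of $(z,t)$ alone.

Whenever we prove membership in these spaces, the bounds obtained depend only on $\alpha$ and on the bounds assumed.

## 3. Equations on the model cone

In the frame $d\zeta,d\bar\zeta,dz$, a component of a symmetric 2-tensor satisfies
$$u(\theta+\alpha)=e^{ij\alpha}u(\theta) \tag{3.1}$$
for some integer $|j|\le2$. It therefore has an expansion $\sum u_\nu(r,z,t)e^{i\nu\theta}$ over $\nu\in j+\frac{2\pi}\alpha\mathbb Z$. Fix $\mu\in(0,1)$ smaller than all the nonzero $|\nu|$, for all the angles $\alpha_i$, and set $\gamma=\mu/2$. In particular
$$1+\gamma<\frac{2\pi}{\alpha}-1\qquad\text{if }\alpha<\pi. \tag{3.2}$$

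**Lemma 3.1.** *If a symmetric 2-tensor $u$ with $|u|\le1$ solves the heat equation of $g_\alpha$ on $Q_1$, there is $q\in P$ with $|q|\le1$ and $|u-q|\le C\rho^\mu$ on $Q_\rho$ for all $\rho\le1$.*

*Proof.* Interior estimates at scale $r$ give $|u_\nu|\le C(1+\nu^2)^{-1}$ on $Q_{3/4}$. The function $u_\nu$ is annihilated by
$$\partial_t-\partial_r^2-r^{-1}\partial_r-\partial_z^2+\nu^2r^{-2}.$$
For $\nu\neq0$, $t\le t_0$ and a large fixed $K$, both $Kr^\mu+(z-z_0)^2+t_0-t$ and $r^{-\mu}$ are supersolutions. Compare $u_\nu$ with a multiple of the first plus an arbitrarily small multiple of the second, and evaluate at $(z,t)=(z_0,t_0)$. This gives $|u_\nu|\le C(1+\nu^2)^{-1}r^\mu$ on $Q_{1/2}$.

The modes with $\nu=0$ form a $P$-valued function. It is a bounded axisymmetric solution of the Euclidean heat equation off a line, so it is smooth. Let $q$ be its value at the origin. ∎

The next lemma will be used for both the nonlinear equation and its linearization. The use of $|u-q|^2$ as a subsolution is a classical device for systems with quadratic growth.

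**Lemma 3.2.** *There are $\eta,C>0$, depending only on the angles, with the following property. Let $A$ be symmetric, let $A$ and the symmetric 2-tensor $u$ be smooth on $Q_1$, and suppose that $|A-\mathrm{Id}|\le\eta$, $|u|\le\varepsilon\le\eta$ and*
$$|\partial_tu-\partial_i(A^{ij}\partial_ju)|\le|\partial u|^2+\eta\varepsilon r^{\gamma-2}.$$
*Then there is $q\in P$ with $|u-q|\le C\varepsilon\rho^\gamma$ on $Q_\rho$ for all $\rho\le1$.*

*Proof.* Claim: there are $\kappa,\eta>0$ such that, if $|A-\mathrm{Id}|\le\eta$, $|u|\le1$ and
$$|\partial_tu-\partial_i(A^{ij}\partial_ju)|\le\eta(|\partial u|^2+r^{\gamma-2})$$
on $Q_1$, then $|u-q|\le\kappa^\gamma$ on $Q_\kappa$ for some $q\in P$.

Let $q\in P$, $|q|\le1$ and $\eta\le1/6$. The function $v=|u-q|^2$ satisfies
$$\partial_tv-\partial_i(A^{ij}\partial_jv)\le4\eta r^{\gamma-2}-|\partial u|^2.$$
By Lemma 2.2 this holds across the axis, so $\iint_{Q_{3/4}}|\partial u|^2\le C$. By Aronson's Gaussian upper bound [A], the heat potential of $r^{\gamma-2}$ is at most $C\int_0^1t^{\gamma/2-1}dt<\infty$. Subtracting it and using the mean value inequality for subsolutions, we get
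$$\sup_{Q_\kappa}v\le\frac C{|Q_{2\kappa}|}\iint_{Q_{2\kappa}}v+C\eta, \tag{3.3}$$
with $C$ independent of $\kappa\le1/4$.

Suppose the claim fails for a given $\kappa$ and a sequence $u_m$ with $\eta_m\to0$. By the energy bound and the Aubin–Lions lemma, a subsequence converges in $L^2(Q_{3/4})$ to a bounded solution of the heat equation. With $q$ from Lemma 3.1, (3.3) gives
$$\limsup_m\ \sup_{Q_\kappa}|u_m-q|\le C\kappa^\mu.$$
This is a contradiction if $C\kappa^\mu<\kappa^\gamma$, and the claim follows.

Now apply the claim successively to $\big(u(\kappa^kx,\kappa^{2k}t)-q_k\big)/(\varepsilon\kappa^{k\gamma})$, starting with $q_0=0$. We obtain $q_k\in P$ with $|u-q_k|\le\varepsilon\kappa^{k\gamma}$ on $Q_{\kappa^k}$. Take $q=\lim q_k$. ∎

The restriction on the angle comes from the next lemma. Set $\Delta_\perp=\partial_1^2+\partial_2^2$.

**Lemma 3.3.** *Let $\alpha<\pi$ and $-1<s\le1+\gamma$, with $s\ne0,1$. Suppose that $u$ satisfies (3.1) and $\Delta_\perp u\in\mathcal A^{s-2}$.*

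1. *If $j=0$, $s>0$ and $u\in\mathcal A^0$, then $u\in\mathcal S+\mathcal A^s$.*
2. *If $j=1$ and $u\in\mathcal A^{s_0}$ for some $s_0>-1$, then $u\in\mathcal S\zeta+\mathcal A^s$.*

*Proof.* We have $(r\partial_r)^2u_\nu-\nu^2u_\nu=O(r^s)$, with constants decaying rapidly in $\nu$. If $j=0$, then $\nu=0$ or $|\nu|>2$. If $j=1$, then $\nu=1$ or $|\nu|>1+\gamma$, by (3.2). Hence $s^2\ne\nu^2$, and variation of constants gives
$$u_\nu=a_\nu r^{|\nu|}+b_\nu r^{-|\nu|}+O(r^s),$$
with $\log r$ in place of $r^{-|\nu|}$ when $\nu=0$.

The assumed bound on $u$ forces $b_\nu=0$. The term $a_\nu r^{|\nu|}$ is controlled by its value at a fixed radius. It is $O(r^s)$ except possibly for $\nu=0$ in (1) and $\nu=1$ in (2). Now sum over $\nu$. The construction commutes with $D^I$ and $\partial_\theta$, and the ODE controls the radial derivatives. ∎

## 4. Local existence

In this section and the next, all $\alpha_i\le\pi$.

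**Theorem 4.1.** *There is $\delta>0$, depending only on the angles, and for each model metric $\bar g$ there is $\tau=\tau(\bar g)>0$, such that the following holds. Every cone metric $g_0$ with $|g_0-\bar g|_{\bar g}\le\delta/2$ is the initial value of a smooth Ricci flow $G(t)$ on $N\times[0,\tau]$ with these properties.*

*(a) The $G(t)$ are cone metrics with angles $\alpha_i$, with constants independent of $t$.*

*(b) $|\mathrm{Ric}|\le C(r^2+t)^{\lambda-1}$ for some $\lambda\in(0,1)$, and $\nabla R$ is bounded on $N\times[s,\tau]$ for each $s>0$.*

*(c) Near $\Sigma$ there is a function $\varrho(x,t)$, comparable to $r^2$, with $(\partial_t-\Delta)\varrho\le-1$.*

*(d) If $g_0$ has bounded curvature, then the curvature is bounded on $N\times[0,\tau]$.*

We use the Ricci–DeTurck equation
$$\partial_tg=-2\,\mathrm{Ric}+\mathcal L_Wg,\qquad W^k=g^{ij}(\Gamma^k_{ij}-\bar\Gamma^k_{ij}). \tag{4.1}$$
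Near $\Sigma$, in coordinates with $\bar g=g_\alpha$, it reads
$$\square g=g^{-1}*g^{-1}*\partial g*\partial g,\qquad\square=\partial_t-g^{ij}\partial_i\partial_j. \tag{4.2}$$

We need two standard facts from Shi [Sh] and Simon [Si]. They hold as long as $|g-\bar g|$ is below a universal constant.

**(F1)** On a compact domain, with $\bar g$ flat and $g(0)=\bar g$ near the boundary, the Dirichlet problem for (4.1) has a smooth solution, and it can be continued as long as this smallness persists. It satisfies
$$(\partial_t-g^{ij}\bar\nabla_i\bar\nabla_j)|g-\bar g|^2\le C\sup|\mathrm{Rm}(\bar g)|.$$

**(F2)** All derivatives satisfy interior estimates, up to $t=0$ for smooth initial data. In particular, let $p$ be constant and $|g-p|\le\varepsilon$ on a Euclidean cylinder $B_\rho\times(t-\rho^2,t]$. Regarding (4.2) as linear in $g-p$, one gets $\rho^k|\partial^kg|\le C_k\varepsilon$ at the center. The same holds for a cylinder cut off at $t=0$, if $g(0)$ satisfies bounds of this form.

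We first study an arbitrary solution of (4.2) on $Q_1$ with $|g-g_\alpha|\le\delta$. Nothing is assumed about it on the axis.

**Proposition 4.2.** *If $\delta$ is small, then $g\in\mathcal S+\mathcal A^\gamma$. If also $|g-p|\le\varepsilon$ for some $p\in P$, then*
$$|\partial^kg|\le C_k\varepsilon r^{\gamma-k}\quad\text{on }Q_{1/2}\qquad(k\ge1). \tag{4.3}$$

*Proof.* We may assume $\varepsilon\le\delta$. There is a universal $\Lambda$ with $|\partial_tg-\partial_i(g^{ij}\partial_jg)|\le\Lambda|\partial g|^2$. Apply Lemma 3.2 to $\Lambda(g-p)$ around each point of the axis, and then (F2) at scale $r$. This proves (4.3), in fact on every $Q_\rho$ with $\rho<1$.

Call $u$ *regular* if on each such $Q_\rho$ it is bounded and $|\partial^ku|\le C_kr^{\gamma-k}$ for $k\ge1$. We prove by induction that every $D^Ig$ is regular. The first assertion then follows by letting $r\to0$.

We begin with an observation. Suppose that $w$ is bounded and
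$$|\partial_tw-\partial_i(g^{ij}\partial_jw)|\le Cr^{\gamma-1}|\partial w|+Cr^{\gamma-2}(|w|+1). \tag{4.4}$$
By Young's inequality, Lemma 3.2 applies to a small multiple of $w$ on sufficiently small cylinders around the axis. Together with interior $L^p$ estimates at scale $r$, it shows that $w$ is $C^{\gamma/2}$ in $(z,t)$, uniformly in $(r,\theta)$.

Suppose all tangential derivatives of order at most $|I|$ are regular, and let $u=D^Ig$. Then $\square u$ is a sum of terms
$$a\,\partial^2D^Jg\quad(J<I),\qquad a\,\partial D^Jg\,\partial D^Kg\quad(J+K\le I),$$
where each $a$ is a smooth function of the $D^Lg$ with $L\le I$. So $u$ satisfies (4.4) and is $C^{\gamma/2}$ in $(z,t)$.

Let $e$ be the direction of $z$ or of $t$, and for $0<s\le1$ and small $h>0$ put
$$w_h=h^{-s}\big(u(\cdot-he)-u\big).$$
For $J<I$, the difference quotients of $D^Jg$ are regular uniformly in $h$. Hence $w_h$ satisfies (4.4) uniformly in $h$. If $u$ is $C^s$ in the direction $e$, then $w_h$ is uniformly bounded, hence uniformly $C^{\gamma/2}$. By [CC, Lemma 5.6], this implies that $u$ is $C^{s+\gamma/2}$ in that direction when $s+\gamma/2<1$, and Lipschitz when $s+\gamma/2>1$.

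After finitely many steps, $\partial_eu$ is bounded. It satisfies (4.4), so Lemma 3.2 and Schauder estimates at scale $r$ show that it is regular. ∎

So far the curvature is only $O(r^{\gamma-2})$. For a vector field $Y$, write $Y^\perp=Y^1+iY^2$. This satisfies (3.1) with $j=1$.

**Proposition 4.3.** *On $Q_{1/2}$ we have $|\partial R|\le C$, $|W^\perp|\le Cr$ and*
$$|\partial^k\mathrm{Ric}|+|\partial^{k+1}W|\le C_kr^{\gamma-k}\qquad(k\ge1). \tag{4.5}$$

*Proof.* If $\alpha=\pi$, pass to the double branched cover. By Proposition 4.2, $g$ is a Hölder continuous weak solution of finite energy across the axis. Such solutions of parabolic systems with quadratic growth are smooth, with interior estimates [GS]. By symmetry $W^\perp=0$ on the axis, and we are done.

Let $\alpha<\pi$. The operator $\square=\partial_t-W-\Delta_g$ is the heat operator of the Ricci flow locally associated with $g$. If $\square f=0$, the usual identities under Ricci flow give
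$$\square|\nabla f|^2=-2|\nabla^2f|^2,\qquad\square\Delta_gf=2\langle\mathrm{Ric},\nabla^2f\rangle.$$
We have $\square x^a=0$ and $\Delta_gx^a=-W^a$. Put $H^a=\nabla^2x^a\in\mathcal A^{\gamma-1}$ and $V=\nabla z$. Then $V^a=\langle\nabla z,\nabla x^a\rangle$ and $\mathcal L_Vg=2H^3$. So both $Y=V$ and $Y=W$ satisfy
$$\square Y^a=-\langle\mathcal L_Yg+E,H^a\rangle,\qquad E\in\mathcal A^0, \tag{4.6}$$
with $E=0$ for $V$ and $E=-\partial_tg$ for $W$.

Claim: if $Y$ solves (4.6), $Y^3\in\mathcal A^0$, and $Y^\perp\in\mathcal A^s$ for some $s>-1$, then
$$Y^3\in\mathcal S+\mathcal A^{1+\gamma},\qquad Y^\perp\in\mathcal S\zeta+\mathcal A^{1+\gamma}. \tag{4.7}$$

Say that $Y$ has order $s\in(-1,1]$ if $Y^\perp\in\mathcal A^s$ and $Y^3\in\mathcal S+\mathcal A^{\max(s,0)}$. In that case $\partial Y\in\mathcal A^{s-1}$. Since $\partial_zg\in\mathcal A^0$, the formula
$$(\mathcal L_Yg)_{ij}=Y^k\partial_kg_{ij}+g_{kj}\partial_iY^k+g_{ik}\partial_jY^k \tag{4.8}$$
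gives $\mathcal L_Yg\in\mathcal A^{s-1}$. By Proposition 4.2,
$$g^{ij}\partial_i\partial_j=a\Delta_\perp+b\,\partial_z^2+\mathcal A^\gamma\cdot\partial^2$$
with positive $a,b\in\mathcal S$. Hence (4.6) gives $\Delta_\perp Y^a\in\mathcal A^{s+\gamma-2}$.

Lemma 3.3 now raises the exponent by any amount up to $\gamma$, provided we avoid the values $0$ and $1$. After finitely many steps the exponent exceeds $1$, so $Y$ has order $1$. One more step gives (4.7), and the claim is proved.

By (4.8), the conclusion (4.7) implies $\mathcal L_Yg\in\mathcal S+\mathcal A^\gamma$. Apply the claim first to $V\in\mathcal A^0$. It gives $H^3\in\mathcal A^0$, and therefore $W^3=-\mathrm{tr}_gH^3\in\mathcal A^0$. Since $W^\perp\in\mathcal A^{\gamma-1}$, the claim now applies to $W$. This gives the bounds on $W$, and
$$2\,\mathrm{Ric}=\mathcal L_Wg-\partial_tg\in\mathcal S+\mathcal A^\gamma.$$
Finally, $\square R=2|\mathrm{Ric}|^2\in\mathcal A^0$. The same iteration with Lemma 3.3(1) gives $R\in\mathcal S+\mathcal A^{1+\gamma}$, so $\partial R$ is bounded. ∎

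*Proof of Theorem 4.1 (a)–(c).* Let $N_j=\{r\ge2^{-j}\}$. Solve the Dirichlet problem on $N_j$, with initial value a convex combination of $g_0$ and $\bar g$ which equals $\bar g$ near $\partial N_j$ and $g_0$ on $N_{j-1}$. By (F1) and the maximum principle,
$$|g-\bar g|^2\le\delta^2/4+C(\bar g)t.$$
So the solutions exist and satisfy $|g-\bar g|\le\delta$ up to a time $\tau(\bar g)\le1$. By (F2), a subsequence converges to a smooth solution $g$ on $N\times[0,\tau]$.

We next estimate $g$ near $\Sigma\times\{0\}$. Let $p_X$ be the limit of $g_0$ at $X\in\Sigma$. As in Lemma 3.2, $|g-p_X|^2$ is a weak subsolution of $\partial_t-\partial_i(g^{ij}\partial_j\,\cdot)$ on a fixed ball around $X$. By (2.1), it lies below the solution with data $C\,d(\cdot,X)^{2\sigma}$ on the parabolic boundary. That solution is Hölder continuous up to $t=0$ [LSU, Chapter III, §10]. After decreasing $\sigma$, so that also $\sigma\le\gamma$, we get
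$$|g-p_X|\le C\big(d(\cdot,X)+\sqrt t\big)^\sigma. \tag{4.9}$$

We claim that for some $\lambda>0$ and all $k\ge1$, near $\Sigma$,
$$|\partial^kg|\le C_kr^{\lambda-k},\qquad|\mathrm{Ric}|+\frac{|W^\perp|}r\le C(r^2+t)^{\lambda-1},\qquad|\partial^k\mathrm{Ric}|\le C_kt^{\lambda-1}r^{\lambda-k}. \tag{4.10}$$
Let $\rho=c\sqrt t$ with a small fixed $c>0$. Where $r\ge\rho/2$, (4.9) and (F2) give $|\partial^kg|\le C_kr^{\sigma-k}$. This implies (4.10) if $3\lambda\le\sigma$.

Where $r<\rho/2$, rescale the cylinder of radius $\rho$ around the nearest point of the axis to $Q_1$. Then (4.3) holds with $\varepsilon=C\rho^\sigma$. The pair $Z=(\mathrm{Ric},\partial W)$ satisfies $|\partial^kZ|\le C_k\varepsilon r^{-2-k}$ for $k\ge0$, as well as (4.5). Taking a geometric mean with weight $\omega=\gamma/(4+2\gamma)$, we get
$$|\partial^kZ|\le C_k\varepsilon^\omega r^{\gamma/2-k}\qquad(k\ge1).$$
Radial integration gives $|Z|\le C\varepsilon^\omega$, and then $|W^\perp|\le C\varepsilon^\omega r$. Scaling back proves (4.10) with $\lambda=\sigma\omega/3$.

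By (4.10), $\log r$ changes by a bounded amount along the trajectories of $-W$. So $-W$ generates diffeomorphisms $\phi_t$ of $N$, with $r\circ\phi_t$ comparable to $r$. The Ricci flow $G=\phi_t^*g$ satisfies (b), and
$$|\nabla^k\mathrm{Ric}|\le C_kt^{\lambda-1}r^{\lambda-k}\qquad(k\ge1).$$
Since $t^{\lambda-1}$ is integrable, the $G(t)$ are uniformly equivalent.

In $\partial_t\partial^kG=-2\partial^k\mathrm{Ric}$, write the right side as $-2\nabla^k\mathrm{Ric}$ plus terms $\nabla^l\mathrm{Ric}$, $l<k$, multiplied by derivatives of $G$ of total order $k-l$. Induction on $k$ and Gronwall's inequality give $|\partial^kG|\le C_kr^{\lambda-k}$, which is (a). For (c), take $\varrho=r^2\circ\phi_t$ and note that $\square r^2=-2(g^{11}+g^{22})\le-1$. ∎

Part (d) needs a maximum principle.

**Proposition 4.4.** *Let $G$ satisfy (a) and (b), and let $0\le s<s_1\le\tau$. Let $u$ be locally Lipschitz on $N\times[s,s_1]$ and bounded on $N\times[s',s_1]$ for each $s'>s$. Suppose that*
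$$(\partial_t-\Delta)u\le Ct^{\lambda-1}u$$
*weakly on $\{u>0\}$, and that $\int u_+\,dV\to0$ as $t\downarrow s$. Then $u\le0$.*

*Proof.* By Lemma 2.2, the inequality for $u_+$ holds across $\Sigma$ when $t>s$. Testing with functions of $t$ alone and using (b), we get $\frac d{dt}\int u_+\,dV\le Ct^{\lambda-1}\int u_+\,dV$. Now apply Gronwall's inequality. ∎

If $u(s)\le0$ and $u\le C(1+|\mathrm{Ric}|)$, the last hypothesis follows from dominated convergence, because $r^{2\lambda-2}$ is integrable.

To prove (d), recall that $(\partial_t-\Delta)|\mathrm{Ric}|\le c|\mathrm{Ric}|^2$ in dimension three. Apply the proposition to $|\mathrm{Ric}|-K(t)$, where $K'=cK^2$ and $K(0)=\sup|\mathrm{Ric}(g_0)|$. This bounds the curvature for a short time, and (b) bounds it afterwards. The proof of Theorem 4.1 is complete.

**Corollary 4.5.** *Let $\mathcal K$ be a closed, convex, $O(3)$-invariant set of curvature operators which is preserved by Hamilton's ODE $\frac d{dt}\mathrm{Rm}=Q(\mathrm{Rm})$. If $\mathrm{Rm}\in\mathcal K$ on $N$ at $t=0$, then this remains true on $[0,\tau]$.*

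*Proof.* Let $\Pi$ be the nearest point projection to $\mathcal K$ and $u=|\mathrm{Rm}-\Pi\mathrm{Rm}|$. The distance to $\mathcal K$ is convex, and it is locally $C^{1,1}$ outside $\mathcal K$. Its gradient $n$ satisfies $\langle n,Q(\Pi\mathrm{Rm})\rangle\le0$. So, with Uhlenbeck's trick as in [H2], on $\{u>0\}$ we have
$$(\partial_t-\Delta)u\le\langle n,Q(\mathrm{Rm})-Q(\Pi\mathrm{Rm})\rangle\le C(1+|\mathrm{Rm}|)u.$$
Proposition 4.4 applies. ∎

## 5. Positive Ricci curvature

Let $g_0$ be a cone metric with $\mathrm{Ric}\ge0$ on $N$ and $\mathrm{Ric}>0$ at some point. We follow Hamilton's argument, and use two of his pointwise results. Here $\mathrm{Ric}^\circ$ is the trace-free Ricci tensor.

**(P1)** [H2, §5] Every compact set of curvature operators with $\mathrm{Ric}>0$ lies in a set $\mathcal K$ as in Corollary 4.5 on which, for some $\varepsilon\in(0,1)$ and $C>0$,
$$\mathrm{Ric}\ge\varepsilon Rg,\qquad|\mathrm{Ric}^\circ|\le CR^{1-\varepsilon}. \tag{5.1}$$
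The set $\{\mathrm{Ric}\ge0\}$ is also preserved by the ODE, and on it the smallest Ricci eigenvalue is nondecreasing.

**(P2)** [H1, §11] If $\mathrm{Ric}>0$ and $0<b\le1/3$, then $F=|\nabla R|^2/R-bR^2+168|\mathrm{Ric}^\circ|^2$ satisfies
$$(\partial_t-\Delta)F\le CR|\mathrm{Ric}^\circ|^2-\tfrac43bR^3$$
with a universal $C$.

Write $R_{\min}(t)$ and $R_{\max}(t)$ for the infimum and supremum of $R$ on $N$.

**Lemma 5.1.** *There are times $0=t_0<t_1<\cdots$, tending to some $T<\infty$, and a Ricci flow $G$ on $N\times[0,T)$ starting at $g_0$, which satisfies (a)–(d) on each $[t_k,t_{k+1}]$ with time measured from $t_k$. For $t\ge t_1$, (5.1) holds. Moreover $R_{\min}(t_1)>0$, $R_{\max}$ is unbounded on $[t_1,T)$, and*
$$R_{\min}(t)^{-1}\le R_{\min}(s)^{-1}-\tfrac23(t-s)\qquad(t_1\le s\le t<T). \tag{5.2}$$

*Proof.* For a cone metric $g$, let $\tau^*(g)>0$ be the supremum of the lengths, at most one, of flows from $g$ with properties (a)–(d). Continue from $G(t_k)$ by such a flow of length at least $\tau^*(G(t_k))/2$. The pieces join smoothly on $N$.

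On the first piece, $\mathrm{Ric}\ge0$ by Corollary 4.5. Its smallest eigenvalue $\ell$ is a supersolution of the heat equation, so $\ell>0$ on $N$ for $t>0$ by the strong maximum principle. Fix a small $\varrho_0<t_1/2$ and consider
$$u=c(t-t_1/2+\varrho-\varrho_0)-\ell\quad\text{on }\{\varrho\le\varrho_0,\ t_1/2\le t\le t_1\}.$$
By (c), $u$ is a subsolution. For small $c>0$ it is negative where $\varrho=\varrho_0$ or $t=t_1/2$. Proposition 4.4, applied to $u_+$ extended by zero, gives $u\le0$. Hence $\inf_N\ell(t_1)>0$.

The curvature at $t_1$ is bounded, so (P1) and Corollary 4.5 give (5.1). Since $(\partial_t-\Delta)R\ge\frac23R^2$, Proposition 4.4 gives (5.2). In particular $T<\infty$.

If $R$ were bounded on $[t_1,T)$, then $G(t)$ would converge uniformly as $t\to T$. For large $k$, all the $G(t_k)$ would then lie within $\delta/2$ of one model metric $\bar g$. This would give $t_{k+1}-t_k\ge\tau(\bar g)/2$, which is impossible. ∎

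**Lemma 5.2.** *There is $\beta\in(0,\varepsilon)$ such that $|\nabla R|\le CR^{3/2-\beta}$ for $t\ge t_1$.*

*Proof.* We first show that $|\nabla R|^2$ is continuous in $L^1$ as $t\downarrow t_k$, for $k\ge1$. As in [Y], solve
$$\partial_tu_j=\Delta u_j+2|\mathrm{Ric}|^2,\qquad u_j(t_k)=R(t_k)$$
on $N_j\times[t_k,t_{k+1}]$ with the Neumann condition. The curvature is bounded on this interval. So the $u_j$ are uniformly bounded, and integration by parts gives
$$\frac d{dt}\int_{N_j}|\nabla u_j|^2\le C\int_{N_j}|\nabla u_j|^2+C.$$
A subsequence converges to a bounded solution on $N$, which equals $R$ by Proposition 4.4. Therefore
$$\limsup_{t\downarrow t_k}\int|\nabla R|^2(t)\le\int|\nabla R|^2(t_k)<\infty.$$
Together with pointwise convergence, this gives convergence in $L^1$.

By (5.1) and (P2), $(\partial_t-\Delta)F\le Cb^{-m}$ with $m=3/(2\varepsilon)$. We can now apply Proposition 4.4 on each piece to $F-\sup F(t_k)-Cb^{-m}(t-t_k)$. It follows that
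$$|\nabla R|^2\le bR^3+Cb^{-m}R\quad\text{on }N\times[t_1,T),$$
with $C$ independent of $b$. At each point choose $b=\min(1/3,R^{-2/(m+1)})$. Since $R\ge R_{\min}(t_1)$, the lemma holds with $\beta=1/(m+1)$. ∎

Myers' argument requires the next lemma.

**Lemma 5.3.** *For a cone metric of bounded curvature, a shortest path in $M$ with endpoints in $N$ does not meet $\Sigma$.*

*Proof.* For $x$ near $\Sigma$, let $w\mapsto Aw+b$ be the affine holonomy on $T_xN$ of the coordinate circle through $x$. At scale $r$ the metric is $C^1$ close to a flat cone, so $|b|$ is comparable to $r$. When $x$ moves with unit velocity $v$, the circle sweeps out area at rate $O(r)$. Since the curvature is bounded, the variation formula for holonomy gives
$$\nabla_vA=O(r),\qquad\nabla_vb=(A-\mathrm{Id})v+O(r).$$

Suppose a unit speed shortest path $c$ first meets $\Sigma$ at $s_0$, and put $y=(A-\mathrm{Id})c'$. For $s$ slightly less than $s_0$, in a parallel frame,
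$$|y'|+|b'-y|\le C|b|.$$
As $s\uparrow s_0$, we have $b\to0$, and $y$ has a limit. This limit is nonzero, since otherwise Gronwall's inequality would give $b\equiv0$. So $r(c(s))$ is comparable to $s_0-s$.

Blowing up at $c(s_0)$ now gives a minimizing line of $g_\alpha$ which meets the axis and is not contained in it. Its projection is a minimizing line through the vertex of a two-dimensional cone of angle less than $2\pi$. No such line exists. ∎

**Lemma 5.4.** *After rescaling, $G(t)$ converges as $t\to T$ to a spherical cone metric with angles $\alpha_i$. The convergence is uniform on $N$ and smooth on compact subsets.*

*Proof.* Fix a large $L$, depending only on $\varepsilon$, and take $x$ with $R(x,t)\ge\frac34R_{\max}$. When $R_{\max}$ is large, Lemma 5.2 and (5.1) give $\mathrm{Ric}\ge\frac\varepsilon2R_{\max}G$ on the ball of radius $LR_{\max}^{-1/2}$ around $x$. By Lemma 5.3 and the second variation formula, this ball is all of $M$. So
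$$\operatorname{diam}\le CR_{\max}^{-1/2},\qquad R_{\max}-R_{\min}\le CR_{\max}^{1-\beta}. \tag{5.3}$$
Since $R_{\min}$ increases and $R_{\max}$ is unbounded, $R_{\min}\to\infty$, and (5.3) holds for all $t$ near $T$. By (5.2), $R_{\max}\le C/(T-t)$.

Set $\psi(t)=\exp\big(\frac23\int_{t_1}^tR_{\min}\big)$ and $\tilde g=\psi G$. Then
$$|\partial_t\tilde g|_{\tilde g}=2\,|\mathrm{Ric}-\tfrac13R_{\min}G|_G\le CR_{\max}^{1-\beta}\le C(T-t)^{\beta-1}.$$
So $\tilde g$ converges uniformly to a metric $g_\infty$ equivalent to $g_0$.

By (5.2), $R_{\min}/\psi$ is nondecreasing. It is bounded above by (5.3), because the diameter of $\tilde g$ is bounded below. Hence the sectional curvatures of $\tilde g$ converge uniformly to a positive constant. On a compact subset of $N$, Shi's local estimates and interpolation give
$$|\nabla^k\mathrm{Ric}|\le C_kR_{\max}^{1+k/2-\beta/2}\qquad(k\ge1).$$
All covariant derivatives of $\partial_t\tilde g$ are therefore integrable in time, and the convergence is smooth there. Normalize $g_\infty$ to have curvature one.

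It remains to identify $g_\infty$ along $\Sigma$. As a uniform limit of cone metrics, it has continuous limits in $P$ along $\Sigma$. So every blow-up sequence centered on $\Sigma$ subconverges to the flat cone of angle $\alpha$.

Take a small cylinder around a point of $\Sigma$, remove the axis, and develop the universal cover into $S^3$. The developing map is Lipschitz, so it extends to the axis, and the holonomy of a meridian fixes the image of the axis. The map is an isometry on balls of radius comparable to $r$. Its blow-ups therefore subconverge to developing maps of the flat cone. It follows that the holonomy is a rotation by $\alpha$ about a great circle, and that small meridians develop into arcs which avoid this circle and wind around it by the angle $\alpha$.

Near the axis, the developing map thus descends to a map $\Phi$ into the spherical model of angle $\alpha$. This map sends axis to axis, is a local isometry elsewhere, and has isometries as its blow-up limits.

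Suppose that $\Phi(x_k)=\Phi(y_k)$ for distinct points tending to one point of $\Sigma$. Rescaling by $\max(d(x_k,y_k),r(x_k))$ shows that $d(x_k,y_k)/r(x_k)\to0$. This contradicts injectivity on balls of radius comparable to $r(x_k)$. So $\Phi$ is locally injective, and by invariance of domain it is the required chart. ∎

Altogether we have proved the main result.

**Theorem 5.5.** *Let $\Sigma$ be a link in a closed, connected, oriented three-manifold $M$. Let $g_0$ be a cone metric with angles $\alpha_i\in(0,\pi]$ whose Ricci curvature is nonnegative on $M\setminus\Sigma$ and positive at some point. Then there is a Ricci flow of cone metrics on a finite interval $[0,T)$, starting at $g_0$, which converges after rescaling to a spherical cone metric on $(M,\Sigma)$ with the same angles.*

## 6. Angles larger than $\pi$

The purpose of this section is to show that Theorem 5.5 is sharp. The obstruction comes from surfaces. By Luo and Tian [LT], a metric of constant positive curvature on $S^2$ with three cone angles in $(0,2\pi)$ satisfies
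$$\alpha_1+\alpha_2-\alpha_3<2\pi. \tag{6.1}$$

**Theorem 6.1.** *Let $\Sigma\subset S^3$ consist of three Hopf fibers. Let $\alpha_1=\alpha_2=\alpha\in(\pi,2\pi)$ and $0<\alpha_3<\min(\pi,2\alpha-2\pi)$. Then there is a cone metric with these angles, bounded curvature and uniformly positive Ricci curvature. There is no spherical cone metric with these angles.*

*Proof.* Take a metric $h_0$ on $S^2$ which is a flat cone of angle $\alpha_i$ near each of three points. By Gauss–Bonnet its average curvature $c$ is positive, since $\sum\alpha_i>2\pi$. Let $u$ be a bounded solution of $\Delta u=K_{h_0}-c$. Near a cone point, $u+cr^2/4$ is bounded and harmonic, so $|\partial^ku|\le C_kr^{1-k}$ for $k\ge1$. The metric $h=e^{2u}h_0$ has curvature $K=ce^{-2u}$.

Choose a connection form $\vartheta$ on the Hopf bundle whose curvature is a constant multiple of the area form of $h$, and which near $\Sigma$ is
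$$\vartheta=dz+\mathrm{const}\cdot\Big(\int_0^re^{2u}s\,ds\Big)d\theta.$$
Then $h+\varepsilon^2\vartheta^2$ is a cone metric. Its Ricci eigenvalues are $K-a\varepsilon^2$, $K-a\varepsilon^2$ and $a\varepsilon^2$, for a constant $a>0$. Taking $\varepsilon$ small proves the first assertion.

Suppose now that a spherical cone metric exists. The group $\pi_1(N)$ is generated by meridians $m_1,m_2,m_3$ whose product is central. Regard the round $S^3$ as the unit quaternions. The holonomy of $m_i$ is $x\mapsto p_ixq_i^{-1}$, with
$$\operatorname{Re}p_i=\operatorname{Re}q_i=\cos(\alpha_i/2)\ne0.$$
Put $p=p_1p_2p_3$ and $q=q_1q_2q_3$. Centrality gives $pp_ip^{-1}=\pm p_i$, and the sign is $+$ because $\operatorname{Re}p_i\ne0$. Likewise $q$ commutes with each $q_i$.

*Case 1: $p\ne\pm1$ or $q\ne\pm1$.* Say $p\ne\pm1$. The $p_i$ lie in one circle subgroup, and left multiplication by this subgroup commutes with the holonomy. We obtain a unit Killing field, locally a Hopf field, which is tangent to $\Sigma$. The closure of its flow is a torus acting on $M=S^3$, and the three components of $\Sigma$ are orbits.

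Torus actions on $S^3$ are conjugate to linear ones [O]. An effective action of $T^2$ has only two one-dimensional orbits, so our torus is a circle. It has no fixed points, and it has three orbits with pairwise linking numbers $\pm1$, so its weights are $\pm1$. The action is therefore free. The quotient is a sphere of curvature $4$ with cone angles $\alpha_i$, contrary to (6.1).

*Case 2: $p,q\in\{\pm1\}$.* We have
$$p\cos(\alpha_3/2)=\operatorname{Re}(p_1p_2)\ge\cos\alpha=-\cos(\alpha-\pi).$$
Since $\alpha_3/2<\alpha-\pi$, this forces $p=1$. Similarly $q=1$. So $\operatorname{Re}(p_1p_2)=\operatorname{Re}(q_1q_2)$, and the pairs $(p_1,p_2)$ and $(q_1,q_2)$ are conjugate. The triples are then conjugate too, which means that the holonomy fixes a point $x_0\in S^3$.

The inner product of the developing map with $x_0$ is now a function $f$ on $M$. Near $\Sigma$ it has the form $\cos r\cos(z-z_0)$. Thus $f$ is a Morse function whose only critical points are local maxima and minima. Since $M$ is connected, $f$ has exactly one local maximum. But $f$ attains the value $1$ on each of the three components of $\Sigma$, a contradiction. ∎

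**Remark 6.2.** The proof of Theorem 5.5 does not use uniqueness of the flow, and uniqueness is not proved here. Singular sets with vertices are not treated either.
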